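\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Jeu de taquin, bumping routes and Brownian motions]
{Fluctuations of jeu de taquin paths and bumping routes, transition
measure and coalescing Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A standard Young tableau carries two families of paths: the sliding
paths of jeu de taquin and the bumping routes of Schensted insertion.
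For a Plancherel distributed tableau with $n$ boxes their limit shapes
were found by Romik and \'Sniady. In this article we find their
fluctuations. These are of order $n^{1/4}$, a single path converges to
a Brownian motion, and finitely many nearby paths converge to
coalescing Brownian motions. In particular, the second class particle
of the Plancherel growth process is diffusive, and the position of the
box created by Schensted insertion is asymptotically Gaussian, as
conjectured by Marciniak and \'Sniady. The proof has two ingredients.
The distribution function of the Jucys--Murphy element, evaluated along
a path, is an exact martingale. Moreover, the planar approximation to
this distribution function remains accurate below the scale of the
fluctuations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Paths in large random Young tableaux}
Let $\xi_1,\xi_2,\dots$ be independent and uniformly distributed on
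$[0,1]$. The Robinson--Schensted algorithm applied to this sequence
produces Young diagrams $\emptyset=\lambda^0\subset\lambda^1\subset
\cdots$, known as the Plancherel growth process. It is recorded by the
infinite standard tableau $T$ with the entry $n$ in the box
$\lambda^n\setminus\lambda^{n-1}$. We write $T_{\leq n}$ for the part of
$T$ with entries at most $n$. The box in row $i$ and column $j$ has
content $j-i$, and we specify boxes on the boundary of a diagram by
their contents.

A \emph{sliding path} starts in some box and always moves from $(i,j)$
to whichever of $(i+1,j)$, $(i,j+1)$ has the smaller entry. Its position
at time $n$ is its last box inside $\lambda^n$. We denote by $X_n$ the
position of the sliding path which starts in $(1,1)$. For a non-integer
$\zeta<k$ we denote by $Y_k(\zeta)$ the box created by the row insertion
of $\zeta$ into $T_{\leq k}$. As $k$ grows, $Y_k(\zeta)$ runs along the
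\emph{bumping route} of $\zeta$.

Let $\sigma(u)=\frac{1}{2\pi}\sqrt{4-u^2}$ be the semicircle density on
$[-2,2]$ and let $F$ be its distribution function. Romik and \'Sniady
\cite{RS15} proved that $X_n/\sqrt n$ converges almost surely to a random
variable $U$ with density $\sigma$, and they identified $X_n$ with a
second class particle in the exclusion process driven by $T$. They also
found the limit shapes of bumping routes \cite{RS16}, which amount to
$Y_k(\zeta)\approx\sqrt{k}\,F^{-1}(\zeta/k)$. The far end of a bumping
route, near the first column, was described in \cite{MMS21}.

It is natural to ask how the paths fluctuate around these limits. The
strongest result known to us is due to Marciniak and \'Sniady
\cite{MS23} and concerns the last box of a bumping route. They proved
that it has Gaussian fluctuations in a random tableau whose shape
satisfies suitable assumptions on its transition measure. For the
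tableau produced by a random sequence they left the statement as a
conjecture. In this article we prove that conjecture. We also go beyond
the last box: we determine the fluctuations along the whole of a sliding
path or a bumping route, and the joint law of several paths.

\subsection{The main technical problem: the transition measure on short
intervals}
\label{subsec:idea}
Kerov's transition measure of a diagram with $n$ boxes is the
distribution of the Jucys--Murphy element, and it lives on the scale
$\sqrt n$. We need its distribution function with an error
$o(n^{-1/4})$, at all times simultaneously.

A related tool is the genus expansion of \'Sniady \cite{Sn06}, which builds on
the work of Biane \cite{Bi98} and Okounkov \cite{Ok00}. The moments of
the Jucys--Murphy element have an expansion indexed by surfaces, in which
each handle costs a factor of order $1/n$. The planar part of this
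expansion says that the normalized character $\Sigma_k$ on a $k$-cycle
equals the free cumulant $R_{k+1}$ of the transition measure.

Consider now a growing diagram. For $k\geq2$ the sequence
$\Sigma_k(\lambda^n)$ is a martingale. Thus $R_3,R_4,\dots$ are
martingales up to terms of positive genus, while $R_2=n$. The Cauchy
transform $G$ of the transition measure has the inverse function
$1/w+\sum_{k\geq1} R_{k+1}w^k$, so one expects
\begin{equation}
\label{eq:planar}
G_{\lambda^n}(1/w+nw)\approx w .
\end{equation}
The expansion in \cite{Sn06} concerns moments of a fixed order, whereas
our problem involves orders beyond $n^{1/4}$. We work with
\eqref{eq:planar} directly and bound all non-planar corrections at once.

\subsection{The first main result: sliding paths}
A \emph{corner} of a diagram is a removable box. Corners and addable
boxes interlace. For real $x$, the \emph{corner at $x$} is the corner
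between the consecutive addable boxes $s<x\leq s'$, or the nearest corner
if there is no such pair. We put
$$c(u)^2=\frac{\pi}{3}\sqrt{4-u^2}.$$
All Brownian motions have variance $1$ per unit of time.

\begin{theorem}
\label{theo:sliding}
Let $N\to\infty$.
\begin{enumerate}
\item[(a)] Jointly with $U$, and uniformly on compact subsets of
$t\in(0,\infty)$,
$$\frac{X_{\lfloor tN\rfloor}-U\sqrt{tN}}{N^{1/4}}
\ \xrightarrow{\ d\ }\ c(U)\,B(\sqrt t),$$
where $B$ is a standard Brownian motion independent of $U$.
\item[(b)] Fix $u\in(-2,2)$, $t_1,\dots,t_d>0$ and
$y_1,\dots,y_d\in\R$. Let $X^i$ be the sliding path which starts from the
corner of $\lambda^{\lfloor t_iN\rfloor}$ at
$\sqrt{t_iN}\,(u+y_iN^{-1/4})$. Then, jointly in $i$ and uniformly in
$t\in[t_i,\infty)$,
$$N^{1/4}\left(\frac{X^i_{\lfloor tN\rfloor}}{\sqrt{tN}}-u\right)
\ \xrightarrow{\ d\ }\ B_i\left(-\frac{c(u)^2}{\sqrt t}\right),$$
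where $B_1,\dots,B_d$ are coalescing Brownian motions and $B_i$ starts
from $y_i$ at the time $-c(u)^2/\sqrt{t_i}$.
\end{enumerate}
\end{theorem}

Thus, in the time $\sqrt n$, the second class particle behaves like a
Brownian motion with the random drift $U$.

\subsection{The second main result: bumping routes}
Let
$$\En(u)=\frac{(4-u^2)^{3/2}}{12\pi}\qquad\text{for }|u|\leq 2,$$
and $\En(u)=0$ otherwise. Note that $\En=c^2\sigma^2$ on $[-2,2]$. Define
a continuous function $\varphi$ by $\varphi(F(u))=\En(u)$ and $\varphi=0$
on $[1,\infty)$, and put
$$v(t)=t^{3/2}\varphi(1/t).$$
This function vanishes on $(0,1]$ and increases on $[1,\infty)$.

\begin{theorem}
\label{theo:bumping}
Fix $y_1,\dots,y_d\in\R$ and $t_1,\dots,t_d>1$, with repetitions allowed.
Let $\zeta_i=N+y_iN^{3/4}+o(N^{3/4})$ be non-integers and let $k_i$ be
integers with $k_i/N\to t_i$. Then, jointly in $i$,
$$\frac{k_i\,F\big(Y_{k_i}(\zeta_i)/\sqrt{k_i}\big)-N}{N^{3/4}}
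\ \xrightarrow{\ d\ }\ B_i\big(v(t_i)\big),$$
where $B_1,\dots,B_d$ are coalescing Brownian motions and $B_i$ starts
from $y_i$ at the time $0$.
\end{theorem}

Taking all $\zeta_i$ equal gives the finite-dimensional distributions of
a single route.

\subsection{Application: the conjecture of Marciniak and \'Sniady}
Let $\Omega$ be the Logan--Shepp--Vershik--Kerov curve. It equals $|u|$
outside $[-2,2]$, and $\Omega'(u)=\frac2\pi\arcsin\frac u2$ inside.

\begin{corollary}
\label{cor:conjecture}
Let $u\in(-2,2)$, and let $(i_n,j_n)$ be the box created by inserting the
number $F(u)$ into the insertion tableau of $\xi_1,\dots,\xi_n$. Then
$$\frac{(j_n-i_n,\ j_n+i_n)-\sqrt n\,\big(u,\Omega(u)\big)}{n^{1/4}}
\ \xrightarrow{\ d\ }\ c(u)\,\mathcal N\cdot\big(1,\Omega'(u)\big),$$
where $\mathcal N$ is a standard Gaussian variable.
\end{corollary}

\subsection{Overview of the article}
Section \ref{sec:preliminaries} collects the classical facts which we
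use. In Section \ref{sec:calculus} we construct the martingales and state
three technical Claims. The main results are deduced from them in Section
\ref{sec:main}, and the Claims are proved in Section \ref{sec:proofs}.
Section \ref{sec:final} discusses related work and the questions which
remain open.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Young diagrams}

\subsubsection{Transition and co-transition measure}
For the facts in this paragraph and the next see
\cite{Ke93,Ke00,Bi98}. Let $\lambda$ have $n$ boxes and let $d_\lambda$
be the number of its standard tableaux. For an addable box $s$ and a
corner $y$ put
$$p_\lambda(s)=\frac{d_{\lambda+s}}{(n+1)d_\lambda},\qquad
q_\lambda(y)=\frac{d_{\lambda-y}}{d_\lambda}.$$
These are the forward and backward transition probabilities of the Markov
chain $(\lambda^n)$. The transition measure
$\mu_\lambda=\sum_s p_\lambda(s)\delta_s$ has mean $0$ and variance $n$.
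Its Cauchy transform satisfies
\begin{equation}
\label{eq:cauchy}
G_\lambda(z)=\sum_s\frac{p_\lambda(s)}{z-s}
=\frac{\prod_y(z-y)}{\prod_s(z-s)},\qquad
\frac1{G_\lambda(z)}=z-n\sum_y\frac{q_\lambda(y)}{z-y}.
\end{equation}
Adding or removing a box $y$ changes it as follows:
\begin{equation}
\label{eq:addbox}
\frac{G_{\lambda+y}(z)}{G_\lambda(z)}=1+\frac{1}{(z-y)^2-1},\qquad
\frac{G_{\lambda-y}(z)}{G_\lambda(z)}=1-\frac{1}{(z-y)^2}.
\end{equation}
We omit the index $\lambda$ when it is clear.

\subsubsection{Profile and the semicircle law}
Let $\omega_\lambda$ be the profile of $\lambda$, the piecewise linear
function with slopes $\pm1$ whose local minima and maxima are the addable
boxes and the corners. Then
\begin{equation}
\label{eq:markov}
\log G_\lambda(z)=-\frac12\int\log(z-s)\,\omega_\lambda''(s)\,ds .
\end{equation}
Let $\sigma_n$ be the semicircle law dilated by $\sqrt n$, and let $g_n$
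be its Cauchy transform. We have $|g_n|\leq n^{-1/2}$ and
$z=1/g_n(z)+n\,g_n(z)$. Formula \eqref{eq:markov} also holds for $g_n$
and the profile $\Omega_n(s)=\sqrt n\,\Omega(s/\sqrt n)$.

\subsubsection{Row insertion}
We use the following facts; see \cite{Fu97} and \cite[Appendix 1]{St99}.
\begin{enumerate}
\item[(RS1)] If two distinct numbers are inserted in succession, the
second new box has a smaller content than the first if and only if the
second number is smaller.
\item[(RS2)] Given $T_{\leq n}$, the insertion tableau of
$\xi_1,\dots,\xi_n$ is uniformly distributed among the tableaux of shape
$\lambda^n$ with entries in $[0,1]$. Reverse insertion from the box
$\lambda^n\setminus\lambda^{n-1}$ ejects $\xi_n$.
\item[(RS3)] The recording tableau of $1-\xi_n,\dots,1-\xi_1$ is the
image of $T_{\leq n}$ under Sch\"utzenberger's involution. It has the
entry $n$ in the box $X_n$.
\end{enumerate}

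\subsection{Coalescing Brownian motions}
Brownian motions started at given points of space-time are
\emph{coalescing} if they move independently until they meet, and
together afterwards. These are the finite marginals of the Brownian web
\cite{FINR04}. The web can be coupled with a backward copy of itself so
that forward and backward paths do not cross \cite{TW98,SSS17}. We use the
following consequence. Let $B_i$ start from $y_i$ at the time $0$, and let
the coalescing motions $\hat B_i$ run backward in time from $\theta_i$ at
the times $s_i>0$. Then
\begin{equation}
\label{eq:duality}
\Prob\big(B_i(s_i)<\theta_i\text{ for all }i\big)
=\Prob\big(\hat B_i(0)>y_i\text{ for all }i\big).
\end{equation}

\section{Martingales of marked diagrams}
\label{sec:calculus}

\subsection{Marked diagrams}
A \emph{marked diagram} $(\lambda,x)$ is a diagram together with one of
its corners. We put
$$K(\lambda,x)=\sum_{s<x}p(s),\qquad
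V(\lambda,x)=\sum_{s<x<s'}\frac{p(s)\,p(s')}{s'-s+1}.$$
The first assertion below, and its method of proof, are due to Marciniak
and \'Sniady \cite{MS23}.

\begin{proposition}
\label{prop:moments}
Take a uniformly random tableau of shape $\lambda\vdash n$ with entries in
$[0,1]$. The number ejected by reverse insertion from $x$ has mean
$K=K(\lambda,x)$ and variance $V=V(\lambda,x)$. For a uniformly random
standard tableau the ejected entry has mean $(n+1)K$ and variance
\begin{equation}
\label{eq:variance}
(n+1)(n+2)V-(n+1)K(1-K).
\end{equation}
\end{proposition}

\begin{proof}
Condition on a value of $T_{\leq n}$ with shape $\lambda$ and with $n$ in
the box $x$. By (RS2) we have to find two moments of $\xi_n$. By (RS1),
\begin{align*}
\E\xi_n&=\Prob(\xi_n>\xi_{n+1})=K,\\
\E\xi_n^2&=2\,\Prob(\xi_n>\xi_{n+1}>\xi_{n+2})
=2\sum_{y<x}p(y)K(\lambda+y,y).
\end{align*}
Summing the residues of $G_{\lambda+y}$ to the left of $y$, including the
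one at $y-1$, we obtain from \eqref{eq:addbox}
$$K(\lambda+y,y)=\sum_{s<y}p(s)\left(1+\frac1{(y-s)^2-1}\right)
+\frac12\sum_s\frac{p(s)}{s-y+1}.$$
In $\E\xi_n^2$, a pair of addable boxes at distance $l\geq2$, both to the
left of $x$, thus receives the coefficient
$2+\frac2{l^2-1}+\frac1{1+l}+\frac1{1-l}=2$. The terms with $s=y$ give
$\sum_{y<x}p(y)^2$ and those with $s>x$ give $V$. Hence
$\E\xi_n^2=K^2+V$.

A random real tableau is obtained from a random standard one by replacing
each entry $r$ with the $r$-th of $n$ independent order statistics. The
first two moments of that statistic are $\frac r{n+1}$ and
$\frac{r(r+1)}{(n+1)(n+2)}$, which gives the last assertion.
\end{proof}

\subsection{Forward martingales}
Let $\F_n=\sigma(\lambda^0,\dots,\lambda^n)$. The position $x$ of a
sliding path is a corner of $\lambda^n$. When a box $y$ is added, the
position becomes $y$ if $|y-x|=1$ and does not change otherwise. Two
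sliding paths may merge, but they never change their order.

\begin{proposition}
\label{prop:forward}
Along any sliding path, $K$ and $K^2+V$ are martingales with respect to
$(\F_n)$. Adding the box $y$ changes $K$ by
$$\Delta^+_y=
\sum_{s<x}\frac{p(s)}{(y-s)^2-1}\quad(y>x),\qquad
\Delta^+_y=-\sum_{s>x}\frac{p(s)}{(y-s)^2-1}\quad(y<x).$$
\end{proposition}

\begin{proof}
Apply (RS2), (RS3) and Proposition \ref{prop:moments} to the sequence
$1-\xi_n,\dots,1-\xi_1$. Given $\F_n$, the variable $1-\xi_1$ has mean
$K(\lambda^n,X_n)$ and variance $V(\lambda^n,X_n)$. This proves the
martingale property for the path $X$. By (RS3), the Markov chain
$(\lambda^n,X_n)$ visits every marked diagram with positive probability.
The one-step identities therefore hold for all marked diagrams, and hence
along all sliding paths.

For $y>x$ we sum the residues of $G_{\lambda+y}$ to the left of the new
mark. The extra factor in \eqref{eq:addbox} has poles at $y\pm1$. Such a
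pole lies to the left of the new mark only if $y-1=x$, and then it is
cancelled by the zero of $G_\lambda$ at $x$. This gives the first formula.
For $y<x$ the same argument applies to $1-K$.
\end{proof}

\subsection{Backward martingales}
Let $\G_k=\sigma(\lambda^l:l\geq k)$. Given $\G_k$, the tableau
$T_{\leq k}$ is uniformly distributed. Start a reverse insertion from a
corner of $T_{\leq m}$, chosen as a function of $\lambda^m$, and let $r$
be the ejected entry.

We follow the reverse insertion by deleting the entries $m,m-1,\dots$ one
at a time. Suppose that the current marked diagram is $(\lambda^k,x)$ and
that $k$ lies in the box $y$.
\begin{itemize}
\item If $y\neq x$, the entry $k$ plays no role and the mark stays.
\item If $y=x$ is not in the first row, then $k$ displaces the last entry
of the preceding row. The mark moves to that box, which is the first
corner of $\lambda^{k-1}$ to the right of $x$.
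\item If $y=x$ is in the first row, then $r=k$. We then say that the mark
is at $+\infty$ and that $K=1$.
\end{itemize}
These rules preserve the weak order of any two marks.

\begin{proposition}
\label{prop:backward}
For $k\leq m$ let $Q_k=\E(r\mid\G_k)$. If $k\geq r$, then $Q_k=(k+1)K$
and $\Var(r\mid\G_k)$ is given by \eqref{eq:variance} with $n=k$.
Moreover, in this case $Q_{k-1}-Q_k=k\Delta^-_y-K$, where
$$\Delta^-_y=-\sum_{s<x}\frac{p(s)}{(y-s)^2}\quad(y>x),\qquad
\Delta^-_y=\sum_{s>x}\frac{p(s)}{(y-s)^2}\quad(y\leq x).$$
If $k<r$, then $Q_k=r$ and the conditional variance is zero.
\end{proposition}

\begin{proof}
The conditional mean and variance are given by Proposition
\ref{prop:moments}. It remains to check that $K$ changes by $\Delta_y^-$.
For $y>x$ we sum the residues of $G_{\lambda-y}$ to the left of $x$,
using \eqref{eq:addbox}. For $y\leq x$ the poles of $G_{\lambda-y}$ to
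the right of the new mark are its poles to the right of $x$, and we sum
these residues instead.
\end{proof}

\subsection{Regular diagrams}
We call a diagram $\lambda$ with $n$ boxes \emph{regular} if
\begin{enumerate}
\item[(i)] it has at most $3\sqrt n$ rows and at most $3\sqrt n$ columns;
\item[(ii)] the distribution functions of $\mu_\lambda$ and $\sigma_n$
differ by at most $n^{-2/7}$;
\item[(iii)] $|\omega_\lambda-\Omega_n|\leq n^{2/9}$ on
$[-2\sqrt n,2\sqrt n]$.
\end{enumerate}
The values of the exponents are not important. What matters is that
$\frac12-\frac27<\frac29<\frac14$.

\begin{claim}
\label{claim:regular}
The probability that $\lambda^n$ is not regular is $O(n^{-l})$ for every
$l$.
\end{claim}

The next Claim says that the martingales have small increments, and that
their variance is produced near the mark.

\begin{claim}
\label{claim:estimates}
Uniformly over marked regular diagrams $(\lambda,x)$ with $n\to\infty$
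boxes,
\begin{gather}
\label{eq:KV}
K=F(x/\sqrt n)+O(n^{-2/7}),\qquad \sqrt n\,V=\varphi(K)+o(1),\\
\label{eq:jumps}
\max_y|\Delta^\pm_y|=O(n^{-2/7}),\\
\label{eq:far}
\sum_{|y-x|\geq n^{2/9}}p(y)(\Delta_y^+)^2
+\sum_{|y-x|\geq n^{2/9}}q(y)(\Delta_y^-)^2=O(n^{-3/2-2/9}).
\end{gather}
\end{claim}

\subsection{A criterion for convergence}
Let $I\subset[-\infty,\infty]$ be a compact interval and let
$f\colon I\to\R$ be continuous and non-increasing. For each $N$ consider a
discrete filtration. Its times are deterministic points of $I$, either
finite in number or increasing to the right endpoint, and their mesh
tends to zero as $N\to\infty$.

Let $Z^1,\dots,Z^d$ be bounded martingales for this filtration, viewed as
step functions on $I$. The martingale $Z^i$ is defined from a
deterministic time $s_i^N\to s_i$ onward. Let $W^i\geq0$ be bounded
adapted processes such that $(Z^i)^2+W^i$ are martingales. The bounds may
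depend on $N$. We write $dZ_k=Z_{k+1}-Z_k$.

\begin{claim}
\label{claim:criterion}
Suppose that, as $N\to\infty$,
\begin{enumerate}
\item[(A)] $Z^i(s_i^N)\to y_i$ in probability, and $\sup_k|dZ_k^i|\to0$
in $L^4$;
\item[(B)] $\sup|W^i-f|\to0$ in $L^2$;
\item[(C)] for all $i\neq j$ and $\delta>0$,
$$\E\sum_k\mathbf 1\big[|Z_k^i-Z_k^j|\geq\delta\big]\,
|dZ_k^i\,dZ_k^j|\to0;$$
\item[(D)] almost surely, no difference $Z^i-Z^j$ takes both a positive
and a negative value.
\end{enumerate}
Then $(Z^1,\dots,Z^d)$ converges in law, in the uniform topology, to
$\big(B_i(-f(\cdot))\big)_{i\leq d}$. Here the $B_i$ are coalescing
Brownian motions, and $B_i$ starts from $y_i$ at the time $-f(s_i)$.
\end{claim}

\section{Brownian limits of paths}
\label{sec:main}

In this section we only use diagrams $\lambda^n$ with $n\geq aN$, for a
fixed $a>0$. By Claim \ref{claim:regular} all of them are regular, except
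on an event of probability $O(N^{-l})$ for every $l$. The processes
$Z^i$ and $W^i$ below are bounded by a fixed power of $N$, so that this
event does not affect (A) or (B).

\subsection{Sliding paths}

\begin{proof}[Proof of Theorem \ref{theo:sliding}(b)]
Let $M_n^i=K(\lambda^n,X_n^i)$, and at the time $n/N$ put
$$Z^i_n=N^{1/4}\big(M^i_n-F(u)\big),\qquad
W_n^i=\sqrt N\,V(\lambda^n,X_n^i).$$
We check the assumptions of Claim \ref{claim:criterion} with
$f(t)=\En(u)/\sqrt t$ on an interval $[a,\infty]$. The martingale
properties are given by Proposition \ref{prop:forward}. Condition (D)
holds because sliding paths keep their order and $K$ is monotone in the
mark.

By (ii) the initial value of $Z^i$ tends to $\sigma(u)y_i$. By
\eqref{eq:jumps} its increments are $O(N^{1/4-2/7})$ on regular diagrams.
This gives (A).

The sum $\E\sum_n(dZ_n^i)^2$ is at most the expected initial value of
$W^i$, which is bounded by \eqref{eq:KV}. Doob's inequality shows that
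$\sup_n|M_n^i-F(u)|\to0$ in probability. On regular diagrams
$$W_n^i=\sqrt{N/n}\,\big(\varphi(M_n^i)+o(1)\big),$$
and (B) follows by bounded convergence.

For (C), let $y$ be the box added to $\lambda^n$. Put $\beta_n^i=0$ if
$\lambda^n$ is regular and $|y-X_n^i|<n^{2/9}$, and
$\beta_n^i=dZ_n^i$ otherwise. By \eqref{eq:far} and Claim
\ref{claim:regular},
$$\E\sum_n(\beta_n^i)^2\leq C\sqrt N\sum_{n\geq aN}n^{-3/2-2/9}\to0 .$$
Suppose that $\lambda^n$ is regular and $|Z_n^i-Z_n^j|\geq\delta$. For
large $N$, \eqref{eq:KV} gives
$$|X_n^i-X_n^j|\geq\delta N^{-1/4}\sqrt n>2n^{2/9},$$
so $y$ is far from at least one of the two marks. Hence, whether or not
$\lambda^n$ is regular,
\begin{equation}
\label{eq:cross}
\mathbf 1\big[|Z_n^i-Z_n^j|\geq\delta\big]\,|dZ^i_n\,dZ^j_n|
\leq|\beta^i_n\,dZ_n^j|+|dZ_n^i\,\beta_n^j| .
\end{equation}
The Cauchy--Schwarz inequality now gives (C).

Thus the $Z^i$ converge to coalescing Brownian motions with the clock
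$-\En(u)/\sqrt t$. By \eqref{eq:KV} and Taylor's formula,
$$\sup_n\left|N^{1/4}\left(\frac{X_n^i}{\sqrt n}-u\right)
-\frac{Z_n^i}{\sigma(u)}\right|\to0$$
in probability. Since $\En/\sigma^2=c^2$, Brownian scaling finishes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:sliding}(a)]
Put $M_n=K(\lambda^n,X_n)$. By \eqref{eq:KV} and the Borel--Cantelli
lemma, $M_n\to F(U)$ almost surely. Fix $a>0$ and let
$m=\lfloor aN\rfloor$. Take integers $x_N$ with
$x_N/\sqrt m\to u\in(-2,2)$ and $\Prob(X_m=x_N)\geq1/N$.

Conditioning on the event $X_m=x_N$ preserves the martingale properties
after the time $m$. It multiplies the probabilities of irregularity by at
most $N$. The preceding proof therefore applies to
$N^{1/4}\big(M_n-F(x_N/\sqrt m)\big)$. We subtract the value at
$t=\infty$ and obtain, conditionally and uniformly in $t\geq a$,
$$N^{1/4}\big(M_{\lfloor tN\rfloor}-F(U)\big)\ \xrightarrow{\ d\ }\
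\sqrt{\En(u)}\,B(1/\sqrt t).$$
By \eqref{eq:KV}, on compact sets of $t\geq a$,
$$N^{-1/4}\big(X_{\lfloor tN\rfloor}-U\sqrt{tN}\big)\ \xrightarrow{\ d\ }\
c(u)\sqrt t\,B(1/\sqrt t).$$
By time inversion the limit has the law of $c(u)B(\sqrt t)$.

This holds for every sequence $(x_N)$ as above. The values of $X_m$ in
$[-2\sqrt m,2\sqrt m]$ which have probability below $1/N$ have total
probability $O(N^{-1/2})$. Finally, $X_m/\sqrt m\to U\in(-2,2)$.
Averaging over $X_m$ gives the asserted joint convergence.
\end{proof}

\subsection{Bumping routes}
We first check that $v$ is monotone. If $F(u)=1/t$, then
$$v(t)=\frac1{12\pi}\left(\frac{4-u^2}{F(u)}\right)^{3/2}.$$
The derivative of $(4-u^2)/F(u)$ has the sign opposite to that of
$2uF+(4-u^2)\sigma$. This last function is clearly positive on $[0,2)$. It
vanishes at $-2$ and has the derivative $2F-u\sigma>0$ on $(-2,0)$, so it
is positive there as well. Hence $v$ increases on $[1,\infty)$.

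\begin{proof}[Proof of Theorem \ref{theo:bumping}]
Fix $\theta_1,\dots,\theta_d\in\R$ and define real numbers $x_i$ by
$$k_i\,F(x_i/\sqrt{k_i})=N+\theta_iN^{3/4}.$$
Let $r_i$ be the entry ejected from $T_{\leq k_i}$ by reverse insertion
from the corner at $x_i$. The tableau $T_{\leq k_i}$ arises by inserting
$r_i$ into a smaller tableau, and this insertion creates the chosen
corner. If $\lambda^{k_i}$ is regular and $N$ is large, there are addable
boxes on both sides of $x_i$, and (RS1) gives
\begin{equation}
\label{eq:switch}
Y_{k_i}(\zeta_i)<x_i\quad\Longleftrightarrow\quad r_i>\zeta_i .
\end{equation}

Let $Q_k^i=\E(r_i\mid\G_k)$. For $k_i\geq k\geq N/2$, at the time $-k/N$,
put
$$Z_k^i=N^{-3/4}(Q_k^i-N),\qquad W_k^i=N^{-3/2}\Var(r_i\mid\G_k).$$
We apply Claim \ref{claim:criterion} with $f(-t)=v(t)$.

By (ii) and Proposition \ref{prop:backward} the initial value of $Z^i$
tends to $\theta_i$. On regular diagrams its increments are
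$O(N^{5/7-3/4})$. This gives (A).

By \eqref{eq:variance} and \eqref{eq:KV}, on regular diagrams
$$W_k^i=(k/N)^{3/2}\,\varphi\big(Q_k^i/(k+1)\big)+o(1).$$
This remains true for $k<r_i$, when the left-hand side and the value of
$\varphi$ both vanish. In particular the initial value of $W^i$ has
bounded expectation. Doob's inequality gives $Q_k^i/N\to1$ in
probability, uniformly in $k$, and (B) follows.

For (C), let $y$ be the box removed from $\lambda^k$. Let $\beta_k^i$ be
zero if $\lambda^k$ is regular and $y$ is at a distance less than
$k^{2/9}$ from the $i$-th mark. Otherwise let it be the increment of
$Z^i$. By Proposition \ref{prop:backward} and \eqref{eq:far},
$$\E\sum_k(\beta_k^i)^2\leq CN^{-3/2}\sum_{N/2\leq k\leq k_i}
\big(k^2\cdot k^{-3/2-2/9}+1\big)\to0 .$$
If one of two entries has already been ejected, its martingale is
constant. Otherwise, on a regular diagram, $|Z_k^i-Z_k^j|\geq\delta$ forces
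the marks to be more than $2k^{2/9}$ apart, by \eqref{eq:KV}. So
\eqref{eq:cross} holds again and gives (C).

Condition (D) holds because marks keep their order. An entry ejected
earlier than another is the larger one, and an ejected entry satisfies
$r\geq k+1\geq(k+1)K$.

Since $\E(r_i-Q^i_{k_i})^2=O(N^{3/2})$, we have $r_i/N\to1$ in
probability. With probability tending to one, the final value of $Q^i$ is
therefore $r_i$. As $v(1/2)=0$, we conclude that
$$\big(N^{-3/4}(r_i-N)\big)_{i\leq d}\ \xrightarrow{\ d\ }\
\big(\hat B_i(0)\big)_{i\leq d},$$
where the coalescing motions $\hat B_i$ run backward from $\theta_i$ at
the times $v(t_i)$. Each $\hat B_i(0)$ has a density. By
\eqref{eq:switch} and \eqref{eq:duality},
$$\Prob\big(Y_{k_i}(\zeta_i)<x_i\text{ for all }i\big)\longrightarrow
\Prob\big(B_i(v(t_i))<\theta_i\text{ for all }i\big).$$
This is the convergence of the required joint distribution functions.
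\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conjecture}]
Replace the entries of the insertion tableau by their ranks. The result
has the law of $T_{\leq n}$ and is independent of the set of entries. Let
$N$ be the number of entries smaller than $F(u)$. Given $N$, the new box
has the law of $Y_n(N+\frac12)$. With probability tending to one,
$|N-nF(u)|\leq n^{2/3}$.

We condition on such a value of $N$ and apply Theorem \ref{theo:bumping}
with $d=1$, $y_1=0$, $k_1=n$ and $t_1=1/F(u)$. It shows that
$$n^{1/4}\left(F\Big(\frac{j_n-i_n}{\sqrt n}\Big)-F(u)\right)$$
is asymptotically centered Gaussian with variance
$F(u)^{3/2}v(1/F(u))=\En(u)$. Dividing by $\sigma(u)$ gives the limit of
the first coordinate. By (iii) and Claim \ref{claim:regular},
$j_n+i_n=\Omega_n(j_n-i_n)+O(n^{2/9})$ with probability tending to one,
which gives the second coordinate.
\end{proof}

\section{Proofs of technical results}
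\label{sec:proofs}

\subsection{The planar approximation}
We now make \eqref{eq:planar} precise. Following a Cauchy transform along
characteristics is a method borrowed from the study of Dyson Brownian
motion; see for example \cite{HL19}. Below, $c$ and $C$ denote positive
absolute constants and $n$ is large.

\begin{proposition}
\label{prop:local}
Except on an event of probability $O(n^{-l})$ for every $l$,
$$\left|\frac{G_{\lambda^n}(z)}{g_n(z)}-1\right|\leq
\frac{2n^{1/40}}{\im z}\qquad
\text{whenever }|\re z|\leq2\sqrt n,\quad n^{1/5}\leq\im z\leq n .$$
\end{proposition}

\begin{proof}
On this domain both transforms are $1$-Lipschitz and
$|g_n(z)|/\im z\geq cn^{-2}$. By a union bound over a grid of mesh
$n^{-3}$, it suffices to prove the estimate for a single $z$, without the
factor $2$.

Put $\eta=\im z$, $w=g_n(z)$ and $b=-\im w>0$. The semicircle law gives
mass at least $c\epsilon^{3/2}$ to the $\epsilon$-neighborhood of any
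point of $[-2,2]$, for $\epsilon\leq1$. Together with
$|w|\leq\min(n^{-1/2},1/\eta)$, this yields
$b\geq c|w|\min(1,\eta^{1/2}n^{-1/4})$. Hence
\begin{equation}
\label{eq:room}
b\eta\geq c\,n^{1/20}|w| .
\end{equation}

For $0\leq k\leq n$ let
$$z_k=1/w+kw,\qquad \eta_k=\im z_k=\eta+(n-k)b,\qquad
e_k=G_k(z_k)-w,$$
where $G_k=G_{\lambda^k}$. Then $z_n=z$ and $e_0=0$. Comparison with an
integral gives
\begin{equation}
\label{eq:sums}
\sum_{j<k}\frac b{\eta_j}\leq\log n,\qquad
\sum_{j<k}\frac b{\eta_j^2}\leq\frac1{\eta_k},\qquad
\sum_{j<k}\frac b{\eta_j^3}\leq\frac1{\eta_k^2}.
\end{equation}
Let $\tau$ be the first $k$ for which $|e_k|>n^{1/40}|w|/\eta_k$. We have
to show that $\tau>n$ with high probability.

\emph{One step.} Let $k<\min(\tau,n)$ and write $G'=G_k'(z_k)$. By
\eqref{eq:room} we have $|e_k|\leq b$. Hence $|G_k(z_k)|\leq2|w|$ and
$$|G'|\leq\sum_s\frac{p(s)}{|z_k-s|^2}=\frac{|\im G_k(z_k)|}{\eta_k}
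\leq\frac{b+|e_k|}{\eta_k}\leq\frac{2b}{\eta_k}.$$
Since $z_{k+1}=z_k+w$ and $|w|\leq1$, it follows that
\begin{align*}
G_k(z_{k+1})&=G_k(z_k)+wG'+O\big(|w|^2b/\eta_k^2\big),\\
\sum_y\frac{p(y)}{(z_{k+1}-y)^2-1}&=-G'+O\big(b/\eta_k^2\big).
\end{align*}
By \eqref{eq:addbox},
\begin{equation}
\label{eq:drift}
\E(e_{k+1}\mid\F_k)-e_k=-e_kG'+O\big(|w|b/\eta_k^2\big).
\end{equation}
Furthermore $|e_k|^2/\eta_k\leq n^{1/20}|w|^2/\eta_k^3\leq
C|w|b/\eta_k^2$ by \eqref{eq:room}. The absolute value of
\eqref{eq:drift} is therefore at most
$$\frac{b\,|e_k|}{\eta_k}+\frac{C|w|b}{\eta_k^2}.$$
Again by \eqref{eq:addbox}, the martingale difference
$e_{k+1}-\E(e_{k+1}\mid\F_k)$ is bounded by $C|w|/\eta_k^2$, and its
conditional variance is at most $C|w|^2b/\eta_k^3$.

\emph{Summation.} Let $\mathcal M_k$ be the sum of the first
$\min(k,\tau)$ martingale differences. Its increments are bounded by
$C|w|/\eta_k^2$. By \eqref{eq:sums}, their conditional variances add up to
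at most $C|w|^2/\eta_k^2$. We apply Freedman's inequality \cite{Fr75} to
the real and imaginary parts. Except with probability
$Cn\exp(-cn^{1/80})$, it gives
$$|\mathcal M_k|\leq n^{1/80}|w|/\eta_k\qquad\text{for all }k\leq n .$$
On this event, for $k\leq\min(\tau,n)$,
$$|e_k|\leq\frac h{\eta_k}+S_k,\qquad\text{where }
h=Cn^{1/80}|w|,\quad S_k=\sum_{j<k}\frac{b\,|e_j|}{\eta_j}.$$
Thus $S_{k+1}\leq(1+b/\eta_k)S_k+hb/\eta_k^2$. Multiplying by
$\eta_{k+1}=\eta_k-b$, we obtain
$$\eta_{k+1}S_{k+1}\leq\eta_kS_k+hb/\eta_k .$$
By \eqref{eq:sums}, $\eta_kS_k\leq h\log n$. Therefore
$|e_k|\leq h(1+\log n)/\eta_k<n^{1/40}|w|/\eta_k$ for all
$k\leq\min(\tau,n)$, and so $\tau>n$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:regular}]
The first row of $\lambda^n$ is the length of a longest increasing
subsequence. It is at least $k$ with probability at most
$\binom nk/k!\leq(e^2n/k^2)^k$. The same bound holds for the first
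column. This takes care of (i).

Assume that the estimate of Proposition \ref{prop:local} holds. Write
$G=G_{\lambda^n}$, $\mu=\mu_{\lambda^n}$ and $\eta=n^{1/5}$, and let
$|x|\leq2\sqrt n$. The measures $\mu$ and $\sigma_n$ have mean $0$ and
variance $n$, so $|G/g_n-1|\leq Cn/y^2$ at $x+iy$ for $y\geq n$.
Consequently
\begin{equation}
\label{eq:vertical}
\int_\eta^\infty\left|\frac{G(x+iy)}{g_n(x+iy)}-1\right|dy
\leq Cn^{1/40}\log n .
\end{equation}

For (ii), note that $\frac d{dy}\arg(x+iy-s)=\re\frac1{x+iy-s}$. Hence
\begin{align*}
\int\arg(x+i\eta-s)\,d(\mu-\sigma_n)(s)
&=-\int_\eta^\infty\re(G-g_n)(x+iy)\,dy\\
&=O(n^{1/40-1/2}\log n).
\end{align*}
The function $\frac1\pi\arg(x+i\eta-s)$ differs from
$\mathbf 1[s>x]$ by at most $\min(1,\eta/|x-s|)$. For
$\eta\leq\varrho\leq n$ we have
$$\mu[x-\varrho,x+\varrho]\leq2\varrho\,|G(x+i\varrho)|
\leq C\varrho/\sqrt n,$$
and likewise for $\sigma_n$. A dyadic decomposition shows that the
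integral of $\min(1,\eta/|x-s|)$ against either measure is
$O(\eta n^{-1/2}\log n)$. The two distribution functions therefore differ
at $x$ by $O(n^{-3/10}\log n)$. By monotonicity the bound extends to
$|x|>2\sqrt n$. This proves (ii).

For (iii), put $\psi=\omega_{\lambda^n}-\Omega_n$. This function is
$2$-Lipschitz, compactly supported, and bounded by $Cn$. Integrating
\eqref{eq:markov} by parts twice gives
$\log(G/g_n)(z)=\frac12\int\psi(s)(z-s)^{-2}ds$. Therefore
$$\int_\eta^\infty\log\left|\frac{G(x+iy)}{g_n(x+iy)}\right|dy
=-\frac12\int\frac{\eta\,\psi(s)}{(x-s)^2+\eta^2}\,ds
=-\frac\pi2\psi(x)+O(\eta\log n).$$
By \eqref{eq:vertical}, $\psi(x)=O(n^{1/5}\log n)$, which proves (iii).
\end{proof}

\subsection{Estimates for regular diagrams}

\begin{proof}[Proof of Claim \ref{claim:estimates}]
Put $D=n^{-2/7}$. The first formula in \eqref{eq:KV} is condition (ii).
For the second, write
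$$V=\int_0^\infty e^{-a}L_-(a)L_+(a)\,da,\qquad
L_\pm(a)=\int_{\pm(s-x)>0}e^{-a|s-x|}\,d\mu_\lambda(s).$$
The integrands defining $L_\pm$ have total variation $2$. Replacing
$\mu_\lambda$ by $\sigma_n$ thus changes $L_\pm$ by at most $2D$, and the
new value is at most $\min(1,1/(a\sqrt n))$. So $V$ changes by
$O(Dn^{-1/2}\log n+D^2)=o(n^{-1/2})$. With $u=x/\sqrt n$ we obtain
\begin{align*}
\sqrt n\,V&=\iint_{s<u<s'}
\frac{\sigma(s)\sigma(s')\,ds\,ds'}{s'-s+n^{-1/2}}+o(1)\\
&=\iint_{s<u<s'}\frac{\sigma(s)\sigma(s')\,ds\,ds'}{s'-s}+o(1),
\end{align*}
uniformly in $u$, because $\sigma$ is bounded and compactly supported.

By antisymmetry we may drop the restriction $s<u$ in the last integral,
if we take a principal value. Since
$\mathrm{p.v.}\int\frac{\sigma(s)\,ds}{s'-s}=\frac{s'}2$ on $(-2,2)$, the
integral equals $\int_u^\infty\frac{s'}2\sigma(s')\,ds'=\En(u)$. Finally,
$\En(u)=\varphi(F(u))=\varphi(K)+o(1)$.

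In the formulas for $\Delta_y^\pm$ the mark lies weakly between $s$ and
$y$. In the case of $\Delta^+_y$ it is different from both. Hence
\begin{equation}
\label{eq:delta}
|\Delta_y^\pm|\leq\sum_s\frac{p(s)}{(s-x)^2+(y-x)^2}.
\end{equation}
Here $s-x$ is a non-zero integer, and $p(s)\leq2D$ by (ii). This proves
\eqref{eq:jumps}.

Let $\varrho=n^{2/9}$. For $t\geq\varrho$, integration by parts gives
$$|G_\lambda(x+it)-g_n(x+it)|\leq\pi D/t=o(n^{-1/2}).$$
So $|G_\lambda(x+it)|\leq2n^{-1/2}$, and \eqref{eq:delta} yields
$$|\Delta_y^\pm|\leq\frac2{\sqrt n\,|y-x|}\qquad
\text{for }|y-x|\geq\varrho .$$
Since $|x|\leq3\sqrt n$ and $|g_n(z)|\geq1/(|z|+\sqrt n)$, we also have
$|G_\lambda(x+i\varrho)|\geq cn^{-1/2}$. Taking imaginary parts in
\eqref{eq:cauchy} at $x+i\varrho$, we find
$$\sum_y\frac{p(y)}{(y-x)^2+\varrho^2}
+\sum_y\frac{q(y)}{(y-x)^2+\varrho^2}\leq\frac C{\sqrt n\,\varrho}.$$
The last two displays imply \eqref{eq:far}.
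\end{proof}

\subsection{Convergence of martingales}

\begin{proof}[Proof of Claim \ref{claim:criterion}]
We begin with a classical energy inequality. Let $J$ be a predictable
process with $J_0=0$ such that $J+H$ is a martingale. We have
$J_m^2\leq2\sum_{k<m}dJ_k\,(J_m-J_k)$. Conditioning the $k$-th term on the
past at time $k$, we may replace $J_m-J_k$ by $H_k-H_m$. Hence
\begin{equation}
\label{eq:energy}
\E J_m^2\leq4\,\E\Big[\sup_k|H_k|\sum_{k<m}|dJ_k|\Big].
\end{equation}

Let $\tilde Z^i=Z^i-Z^i(s_i^N)$, extended by zero to earlier times, and
let $A^{ij}$ be the predictable covariation of $\tilde Z^i$ and
$\tilde Z^j$. The process $A^{ii}+W^i$ is a martingale. By
\eqref{eq:energy} and (B), the final value of $A^{ii}$ is bounded in
$L^2$. Next we apply \eqref{eq:energy} with $J=A^{ii}+f-f(s_i^N)$ and
$H=W^i-f$. It shows that
$$A^{ii}(s)\to f(s_i)-f(s)\quad\text{in }L^2,\qquad s\geq s_i .$$
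The functions $A^{ii}$ are monotone and the limit is continuous, so the
convergence is uniform in probability.

By (A) and the martingale central limit theorem
\cite[Theorem 7.1.4]{EK86}, each $\tilde Z^i$ converges to a Brownian
motion with the clock $-f$. By (A) and Burkholder's inequality
\cite[Theorem 21.1]{Bu73}, $\sup|\tilde Z^i|$ is bounded in $L^4$. The
variation of $A^{ij}$ is dominated by that of $A^{ii}+A^{jj}$. The family
$(\tilde Z^i,A^{ij})_{i,j}$ is therefore tight, with continuous limits.

Consider a subsequential limit, denoted by the same symbols, and put
$Z^i=y_i+\tilde Z^i$. By uniform integrability, $\tilde Z^i$ and
$\tilde Z^i\tilde Z^j-A^{ij}$ are martingales in the filtration generated
by all the limit processes. So $A^{ij}$ is the bracket of $Z^i$ and
$Z^j$.

The indicator in (C) is predictable. Hence the variation of the
prelimit $A^{ij}$ over the times at which $|Z^i-Z^j|\geq\delta$ tends to
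zero. In the limit, $A^{ij}$ is thus constant on every interval on which
$Z^i\neq Z^j$.

By (D), the continuous martingale $Z^i-Z^j$ does not take both signs after
the time $\max(s_i,s_j)$. It is a time change of a Brownian motion, which
takes both signs immediately after its first zero. Therefore $Z^i-Z^j$ is
absorbed at zero.

L\'evy's characterization, applied between consecutive starting and
meeting times, shows that the distinct coordinates move as independent
Brownian motions with the clock $-f$. This identifies every subsequential
limit.
\end{proof}

\section{Final remarks}
\label{sec:final}

\subsection{Connection with the work of Marciniak and \'Sniady}
The number ejected by reverse insertion is the threshold studied in
\cite{MS23}, where all its cumulants are expressed through the transition
measure. We need only the first two, because we follow them in time as
martingales. Claim \ref{claim:regular} supplies the control of the
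transition measure which the Plancherel case requires. The statements
about several paths rest on the locality estimate \eqref{eq:far}.

\subsection{Connection with the genus expansion}
Averaging \eqref{eq:addbox} over the added box gives
$$\sum_yp(y)G_{\lambda+y}(z)-G(z)
=\frac{G(z)\big(G(z-1)-G(z+1)\big)}2=-GG'-\tfrac16GG'''-\cdots .$$
The first term is the Burgers equation of Kerov's differential model
\cite{Ke99}, which conserves the free cumulants $R_3,R_4,\dots$. Each
further term lowers the degree by two, as a handle does in \cite{Sn06}.
The error term in \eqref{eq:drift} bounds all of them together. From this
point of view a sliding path is a random characteristic of the Burgers
equation, and $K$ is the quantity conserved along it.

\subsection{Open questions}
Our theorems concern finitely many paths at a time, and Theorem
\ref{theo:bumping} concerns finitely many levels of each route. We have
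not proved that the set of all paths converges in the topology of
\cite{FINR04}. Nor have we proved that two paths which meet in the limit
merge exactly on the lattice. The latter question is related to the
number of distinct boxes which a single insertion into $T_{\leq n}$ can
create. Theorem \ref{theo:bumping} suggests that this number is of order
$n^{1/4}$.

\end{document}
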